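# The zero set of a Cauchy transform: reflectionless measures and planar elliptic measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if $\bar\partial f$ is a measure, then it gives no mass to the set where $f$ has Lebesgue value zero. We deduce that every reflectionless measure in the plane is rectifiable, and we determine exactly which sets carry one. We also extend Wolff's $\sigma$-finite length theorem to all divergence form operators with Hölder coefficients in arbitrary planar domains.

## 1. Introduction

For a finite complex measure $\mu$ on $\mathbb C$, put
$$\mathcal C_r\mu(z)=\int_{|\zeta-z|>r}\frac{d\mu(\zeta)}{\zeta-z},\qquad \mathcal C\mu=\lim_{r\to0}\mathcal C_r\mu,\qquad \mathcal C_*\mu=\sup_{r>0}|\mathcal C_r\mu|.$$
A measure without atoms is *reflectionless* if $\mathcal C\mu$ exists and vanishes $|\mu|$-almost everywhere. A measure is *rectifiable* if it is absolutely continuous with respect to length on a countable union of rectifiable curves.

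### Previous results

Tolsa and Verdera [TV] asked whether the Cauchy transform of a nontrivial measure can vanish almost everywhere on the measure itself. They ruled this out for measures absolutely continuous with respect to area, and for measures of linear growth and finite curvature.

Melnikov, Poltoratski and Volberg [MPV] observed that the arcsine law is reflectionless, and posed the problem of describing all reflectionless measures. They showed that a reflectionless measure with $\mathcal C_*\mu\in L^1(|\mu|)$ is zero. They also showed that the part of any $\mu$ that is absolutely continuous with respect to area vanishes on $\{\mathcal C\mu=0\}$. Ambrosio, Ponce and Rodiac [APR] proved the corresponding statement for $\Delta u$ on $\{\nabla u=0\}$ in every dimension.

Singular measures on a line are not reflectionless [JP]. Tolsa [T2] proved that a positive measure with $\mathcal C_*\mu<\infty$ almost everywhere is the sum of an atomic part, a rectifiable part and a part of zero linear density. These results leave open singular measures of zero linear density, including those of dimension greater than one.

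Wolff [W], improving Jones and Wolff [JW], proved that planar harmonic measure is carried by a set of $\sigma$-finite length. For $\operatorname{div}A\nabla$ the following was known.

- The same conclusion holds for Lipschitz $A$ in sufficiently Reifenberg flat domains [GPT].
- It holds in all domains when $A$ is symmetric, has constant determinant, and is Hölder continuous or satisfies one of several related conditions [G].
- For general continuous $A$, elliptic measure has dimension at most one [G]. For measurable $A$ even this fails [S].

### New results

Let $B(x,r)$ be the closed disc, and let $\langle g\rangle_{x,r}$ be the area mean of $g$ over it. Put
$$Z(f)=\{x:\ \langle|f|\rangle_{x,r}\to0\text{ as }r\to0\}.$$

**Theorem A.** *Let $U\subset\mathbb C$ be open and $f\in L^1_{\rm loc}(U)$. If $\bar\partial f$ is a locally finite complex measure, then $|\bar\partial f|(Z(f))=0$.*

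**Theorem B.**

1. *For every finite complex measure $\mu$, the restriction of $\mu$ to $\{z:\mathcal C\mu(z)\text{ exists and equals }0\}$ is the sum of an atomic measure and a rectifiable measure. In particular, every reflectionless measure is rectifiable.*
2. *A Borel set carries a nonzero reflectionless measure if and only if it meets some rectifiable curve in positive length.*

Thus the uniqueness statement proposed in [TV] holds, for measures without atoms, exactly on the purely unrectifiable sets. No positivity, growth or integrability hypothesis is needed. We do not classify the densities that reflectionless measures can have on a given curve.

**Theorem C.** *Let $A$ be a real, uniformly elliptic, not necessarily symmetric matrix on $\mathbb R^2$ with locally Hölder continuous entries. The elliptic measure of $\operatorname{div}A\nabla$ in any planar domain is carried by a set of $\sigma$-finite length.*

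### Method

We start from the idea that Yang [Y] used to study boundary values in $R^t(K,\mu)$. A splitting into near and far parts, together with Tolsa's theorems, controls a Cauchy transform outside a set of small analytic capacity. For annihilating measures, the identity $\mathcal C(a\mu)=a\,\mathcal C\mu$ then transfers this control to other objects.

We apply this idea with the zero set of $\mathcal C\mu$ in the role of the boundary. The identity reduces Theorem A to positive measures (§4), which are treated in §3. The capacity estimate also removes the points of infinite density (§5).

## 2. Capacity estimates

Write
$$M_r\mu(x)=\sup_{t\ge r}\frac{|\mu|(B(x,t))}{t},\qquad M\mu=\sup_{r>0}M_r\mu,\qquad \Theta^*\mu(x)=\limsup_{t\to0}\frac{|\mu|(B(x,t))}t.$$
Recall that $\bar\partial\,\mathcal C\mu=-\pi\mu$. Fix a smooth, radial, radially nonincreasing probability density $\psi$, supported in $B(0,1)$ and positive on $B(0,1/2)$. Put $\psi_r=r^{-2}\psi(\cdot/r)$.

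Let $\gamma$ be analytic capacity, extended to Borel sets as the supremum over compact subsets. We use the following theorems of Tolsa [T1, T3]; see also [CY, §2.1]. The constants are absolute, and $\nu$ is any compactly supported complex measure.

- **(F1)** $\gamma(\bigcup_jE_j)\le C\sum_j\gamma(E_j)$ for countably many Borel sets.
- **(F2)** Every compact set $E$ supports a positive measure $\eta$ with $\|\mathcal C\eta\|_{L^\infty(\mathbb C)}\le1$, $M\eta\le1$ and $\eta(E)\ge c\gamma(E)$.
- **(F3)** $\gamma(\{\mathcal C_*\nu+M\nu>t\})\le C\|\nu\|/t$. (For $M\nu$ this is the usual covering argument.)
- **(F4)** $\mathcal C\nu$ exists outside a set of zero analytic capacity.

The first lemma is standard; compare [Y, CPV].

**Lemma 2.1.**

(a) *If $|z-x|\le r$, then $|\mathcal C_r\mu(z)-\mathcal C_r\mu(x)|\le CM_r\mu(x)$.*

(b) *If $\Theta^*\mu(x)=0$, then $\langle|\mathcal C\mu-\mathcal C_r\mu(x)|\rangle_{x,r}\to0$. At such a point, $\mathcal C\mu(x)=0$ if and only if $x\in Z(\mathcal C\mu)$.*

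(c) *$\psi_r*\mathcal C\mu(x)$ is an average of the numbers $\mathcal C_t\mu(x)$, $0<t<r$.*

*Proof.* If $|z-x|\le r$ and $|\zeta-x|>2r$, the kernels at $z$ and $x$ differ by at most $2r|\zeta-x|^{-2}$. If $|\zeta-x|\le2r$, the truncated kernels and the mean over $z$ of $|\zeta-z|^{-1}$ are at most $C/r$. So the quantities in (a) and (b) are at most
$$C\int\frac{r\,d|\mu|(\zeta)}{(r+|\zeta-x|)^2}=C\int_0^\infty\frac{|\mu|(B(x,rs))}{rs}\,\frac{2s\,ds}{(1+s)^3}.$$
This gives (a) and (b). For (c), the mean of $(\zeta-z)^{-1}$ over $|z-x|=t$ is $(\zeta-x)^{-1}$ when $|\zeta-x|>t$, and zero when $|\zeta-x|<t$. ∎

**Lemma 2.2.** *Let $\mu$ have compact support, and let $E\subset V$ be nonempty compact sets. Suppose that whenever $z\notin V$, $x\in E$ is nearest to $z$, and $d=|z-x|$, we have $|\mathcal C_d\mu(x)|+M_d\mu(x)\le\Lambda$. Then*
$$|\mu(E)|\le C\Lambda\gamma(V)+C|\mu|(E^c).$$

*Proof.* Let $\nu=\mu|_{E^c}$ and $g=\mathcal C(\mu|_E)$. For $z\notin V$ we have $g(z)=\mathcal C_{d/2}\mu(z)-\mathcal C_{d/2}\nu(z)$. Lemma 2.1(a) and $|\mu|(B(z,d))\le2\Lambda d$ give
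$$|g(z)|\le C_0\Lambda+\mathcal C_*\nu(z).$$
The compact set $K=V\cup\{z\notin V:|g(z)|\ge(C_0+2)\Lambda\}$ therefore lies in $V\cup\{\mathcal C_*\nu>\Lambda\}$. Off $K$, the function $g$ is holomorphic and bounded by $(C_0+2)\Lambda$. Hence $|\mu(E)|=|g'(\infty)|\le C\Lambda\gamma(K)$. Now apply (F1) and (F3). ∎

**Lemma 2.3.** *Let $S$ be a Borel set with $|\mu|(S)>0$ on which $\mathcal C_*\mu<\infty$.*

(a) *Given $\varepsilon>0$, there are an open disc $D$ and a compact set $E\subset S\cap D$ such that $\mu'=\mu|_D/|\mu|(D)$ satisfies $|\mu'|(E^c)<\varepsilon$, $|\mu'(\mathbb C)|>1-\varepsilon$ and $\sup_E\mathcal C_*\mu'<\infty$.*

(b) *If also $M\mu<\infty$ on $S$, then $\gamma(S)>0$.*

*Proof.* Take a small disc $D$ centred at a point of $S$ that is a $|\mu|$-Lebesgue point of $1_S$ and of $d\mu/d|\mu|$. At points of $D$, restriction to $D$ does not affect the finiteness of $\mathcal C_*\mu$ or of $M\mu$. Inner regularity gives (a).

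In case (b) we can also make $M\mu'$ bounded on $E$. For small $\varepsilon$, Lemma 2.2 with $V=E$ gives $\gamma(E)>0$. ∎

## 3. Subharmonic functions

**Proposition 3.1.** *If $u\in L^1_{\rm loc}(U)$ is subharmonic, then $\Delta u(Z(\nabla u))=0$.*

We use the integral of the logarithm of the gradient, as Carleson and Jones–Wolff [JW] did. The divergence identity below also appears in [CS], and curvature of level sets is used in [BJ, CS], in dimensions at least three.

**Lemma 3.2.** *Let $V$ be smooth and subharmonic on $\mathbb C$. Suppose that near the boundary of $D=B(0,R)$ it is radial, with positive radial derivative. Then*
$$\int_D\log|\nabla V|\,\Delta V\ge-3R-\int_D\Delta V.$$

*Proof.* For $p_\delta=(|\nabla V|^2+\delta)^{1/2}$,
$$\operatorname{div}(\log p_\delta\,\nabla V)=\log p_\delta\,\Delta V+p_\delta^{-2}D^2V(\nabla V,\nabla V).$$
Since $t\log t\ge-1/e$, the flux through $\partial D$ is at least $-3R$. Let $D'=D\cap\{\nabla V\ne0\}$ and $n=\nabla V/|\nabla V|$. Letting $\delta\to0$ gives
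$$\int_D\log|\nabla V|\,\Delta V\ge-3R-\int_{D'}D^2V(n,n).$$
By the coarea formula,
$$\int_{D'}\big(\Delta V-D^2V(n,n)\big)=\int dt\int_{D'\cap\{V=t\}}\operatorname{div}n\,ds.$$
By Sard's theorem, for almost every $t<V|_{\partial D}$ the level set in $D$ is a finite union of smooth Jordan curves. By the maximum principle, $n$ is the outer normal of each curve. Each curve therefore contributes its total curvature $2\pi$, so the last integral is nonnegative. ∎

*Proof of Proposition 3.1.* Let $x\in Z(\nabla u)$. Poincaré's inequality, summed over dyadic radii, shows that $u(x)$ is finite and that $\langle|u-u(x)|\rangle_{x,r}=o(r)$. The submean inequality then gives
$$u(y)-u(x)\le o(|y-x|)\qquad(y\to x).\tag{3.1}$$

Suppose the proposition fails. After rescaling and using Egorov's theorem, we may assume that $u$ is subharmonic near $B(0,1)$ and that there is a compact set $E\subset B(0,1/4)$ with $\Delta u(E)>0$, on which $u$ is bounded below and (3.1) holds uniformly.

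*Step 1: a Lipschitz majorant.* Take $g(z)=a(|z|-1/2)$, with $a$ so large that $g<u$ on $E$ and $g>u$ on $\{3/4\le|z|\le1\}$. Let $\tilde u=\max(u,g)$ in $B(0,1)$ and $\tilde u=g$ outside. This function is subharmonic on $\mathbb C$, equals $u$ on $E$, and satisfies (3.1) there. For some $L\ge a$,
$$\tilde u(y)-u(x)\le L|y-x|\qquad(x\in E,\ y\in\mathbb C).$$
Define
$$v(z)=\sup_{h\in\mathbb C}\big(\tilde u(z+h)-2L|h|\big).$$
Then $v$ is finite and $2L$-Lipschitz. It is subharmonic, being a continuous supremum of subharmonic functions. Moreover $v\ge u$ in $B(0,1)$, $v=u$ on $E$, and $v=g$ near infinity.

If $x\in E$ and $|y-x|\ge2|z-x|$, then $\tilde u(y)-2L|y-z|\le u(x)$. Applying (3.1) for $\tilde u$ to the remaining $y$ gives $v(z)-v(x)\le o(|z-x|)$. Since the means of $v-v(x)$ about $x$ are nonnegative,
$$\langle|v-v(x)|\rangle_{x,r}=o(r)\qquad(x\in E).\tag{3.2}$$

*Step 2: $\Delta v(E)=0$.* Apply Lemma 3.2 to $V_r=\psi_r*v$, $r<1$, on a fixed large disc $D$. We have $|\nabla V_r|\le2L$ and $\int_D\Delta V_r\le4\pi RL$. So, with $C$ independent of $r$,
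$$\int_E\psi_r*\log^+\frac1{|\nabla V_r|}\;d(\Delta v)\le\int_D\log^+\frac1{|\nabla V_r|}\,\Delta V_r\le C.$$
By (3.2), $\sup_{B(x,r)}|\nabla V_r|\to0$ for each $x\in E$. The integrand on the left thus tends to infinity on $E$, and Fatou's lemma gives $\Delta v(E)=0$.

*Step 3: comparison.* This is the classical argument of de la Vallée Poussin and Grishin. For $x\in E$ and small $r$, Jensen's formula gives
$$0\le\int_0^{2\pi}(v-u)(x+re^{i\theta})\,d\theta=\int_0^r\frac{\Delta v(B(x,t))-\Delta u(B(x,t))}{t}\,dt.$$
By Step 2 and Besicovitch's differentiation theorem, $\Delta v(B(x,t))/\Delta u(B(x,t))\to0$ at $\Delta u$-almost every $x\in E$. At such a point the right side is negative for small $r$, a contradiction. ∎

## 4. Proof of Theorem A

The next lemma follows the argument of Hoffman and Rossi [HR].

**Lemma 4.1.** *Let $\sigma$ be a finite positive measure and $E$ a Borel set. Let $\mathcal A$ be a weak-star closed unital subalgebra of $L^\infty(\sigma)$, and $\varphi$ a weak-star continuous character of $\mathcal A$. At least one of the following holds.*

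(i) *There is a probability measure $m\ll\sigma$ with $m(E)>0$ and $\varphi(a)=\int a\,dm$ for all $a\in\mathcal A$.*

(ii) *There is a characteristic function $e\in\mathcal A$ with $e=0$ on $E$ and $\varphi(e)=1$.*

*Proof.* Let $\mathcal K$ consist of the real $u\in L^\infty(\sigma)$ such that for each $t>0$ there is $a\in\mathcal A$ with $\varphi(a)=1$ and $|a|\le\exp(-tu)$. Taking products shows that $\mathcal K$ is a convex cone. It contains all nonpositive functions. Taking exponentials shows that it contains $\operatorname{Re}(a-\varphi(a))$ for each $a\in\mathcal A$.

By weak-star compactness, $\mathcal K$ is closed under bounded almost everywhere convergence. Its intersection with each closed ball is therefore convex and $L^2$-closed, hence weak-star closed. By the Krein–Šmulian theorem, $\mathcal K$ is weak-star closed.

If $1_E\notin\mathcal K$, there is a real $g\in L^1(\sigma)$ with $\int_Eg\,d\sigma>0$ and $\int ug\,d\sigma\le0$ for all $u\in\mathcal K$. Then $g\ge0$ and $\int(a-\varphi(a))g\,d\sigma=0$ for all $a\in\mathcal A$. Normalizing $g\sigma$ gives (i).

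If $1_E\in\mathcal K$, a weak-star cluster point as $t\to\infty$ gives $a\in\mathcal A$ with $|a|\le1$, $a=0$ on $E$ and $\varphi(a)=1$. Then $e=\lim_n((1+a)/2)^n$ satisfies (ii). ∎

To prove Theorem A, multiply $f$ by a cutoff so that it has compact support. Then $f=\mathcal C\mu$ almost everywhere, where $\mu=-\bar\partial f/\pi$. Write $\sigma=|\mu|$ and $\mu=b\sigma$.

*Step 1: zero density.* Let $x\in Z(f)$ be a $\sigma$-Lebesgue point of $b$. For small $t$, $\operatorname{Re}\big(\overline{b(x)}\mu(B(x,t))\big)\ge\sigma(B(x,t))/2$. Since $\psi$ is radially nonincreasing, for small $r$ we get
$$cr^{-2}\sigma(B(x,r/2))\le|\psi_r*\mu(x)|\le Cr^{-1}\langle|f|\rangle_{x,r}.$$
Hence $\Theta^*\mu(x)=0$, and $\mathcal C\mu(x)=0$ by Lemma 2.1(b).

Suppose $\sigma(Z(f))>0$. Choose a compact set $E$ of such points, with $\sigma(E)>0$, on which $\langle|f|\rangle_{x,r}\to0$ uniformly. By Lemma 2.3(b),
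$$S\subset E\text{ Borel},\quad\gamma(S)=0\quad\Longrightarrow\quad\sigma(S)=0.\tag{4.1}$$

*Step 2: the multiplicative identity.* Let $\mathcal N$ be the space of measures $\nu\ll\sigma$ such that $|\mathcal C\nu|\le C_\nu|f|$ area almost everywhere.

For each positive measure $\eta$ on $E$ with $\mathcal C\eta\in L^\infty(\mathbb C)$, put $a_n=\psi_{1/n}*\mathcal C\eta$. Fix a subsequence converging weak-star in $L^\infty(\sigma)$, and call its limit $a_\eta$. For $\nu\in\mathcal N$,
$$\bar\partial(a_n\mathcal C\nu)=-\pi a_n\nu-\pi(\psi_{1/n}*\eta)\,\mathcal C\nu.$$
The last term has $L^1$ norm at most $C\int\psi_{1/n}*|f|\,d\eta$, which tends to zero. Therefore $\bar\partial(\mathcal C\eta\,\mathcal C\nu)=-\pi a_\eta\nu$. Since $\mathcal C\nu$ has compact support,
$$\mathcal C(a_\eta\nu)=\mathcal C\eta\;\mathcal C\nu,\qquad\text{and likewise}\qquad\mathcal C(z\nu)=z\,\mathcal C\nu,$$
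area almost everywhere. In particular, $a_\eta\nu$ and $z\nu$ belong to $\mathcal N$.

Let $\mathcal A_0$ be the unital algebra generated by $z$ and all the $a_\eta$, and let $\mathcal A$ be its weak-star closure. By induction, each $a\in\mathcal A_0$ has a locally bounded function $\hat a$ with $\mathcal C(a\nu)=\hat a\,\mathcal C\nu$ for all $\nu\in\mathcal N$. Consequently, for $a,a'\in\mathcal A_0$,
$$f(\lambda)\,\mathcal C(aa'\mu)(\lambda)=\mathcal C(a\mu)(\lambda)\,\mathcal C(a'\mu)(\lambda)\tag{4.2}$$
for area almost every $\lambda$.

For almost every $\lambda$ we have $\int|\zeta-\lambda|^{-1}d\sigma<\infty$, so $a\mapsto\mathcal C(a\mu)(\lambda)$ is weak-star continuous. Since $L^1(\sigma)$ is separable, $\mathcal A_0$ has a countable weak-star dense subset. Multiplication is separately weak-star continuous. Thus there is a set $G$ of such $\lambda$, of full area, on which $f=\mathcal C\mu$, $\mathcal C(z\mu)(\lambda)=\lambda f(\lambda)$, and (4.2) holds for all $a,a'\in\mathcal A$.

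If $\lambda\in G$ and $f(\lambda)=0$, then $\mathcal C(a\mu)(\lambda)=0$ for every $a\in\mathcal A$. If $f(\lambda)\ne0$, then
$$\varphi_\lambda(a)=\mathcal C(a\mu)(\lambda)/f(\lambda)$$
is a weak-star continuous character with $\varphi_\lambda(z)=\lambda$.

*Step 3: a positive measure that charges $E$.* The characteristic functions in $\mathcal A$ that vanish on $E$ are closed under countable suprema. So there is a largest one, $e_0$.

Suppose alternative (ii) of Lemma 4.1 held for every $\varphi_\lambda$. Then $\varphi_\lambda(e_0)=1$ for all of them, so $\mathcal C(e_0\mu)=\mathcal C\mu$ on $G$. This gives $e_0\mu=\mu$, contrary to $\sigma(E)>0$.

Hence some $\varphi_\lambda$ is represented by a probability measure $m\ll\sigma$ with $m(E)>0$. Note that $m(\{\lambda\})=0$, and that $\nu=(z-\lambda)m$ annihilates $\mathcal A$.

*Step 4: $\mathcal C\nu=0$ at $\sigma$-almost every point of $E$.* Otherwise, (4.1), (F4) and (F1) give a compact set $K\subset E$ with $\gamma(K)>0$ and a constant $c$ such that, on $K$, $\mathcal C_*\nu$ is bounded and $\operatorname{Re}(c\,\mathcal C\nu)>0$. Take a nonzero $\eta$ on $K$ from (F2). By Fubini's theorem, Lemma 2.1(c) and dominated convergence,
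$$0=\int a_\eta\,d\nu=-\lim_n\int\psi_{1/n}*\mathcal C\nu\,d\eta=-\int\mathcal C\nu\,d\eta\ne0,$$
which is impossible.

*Step 5: conclusion.* By differentiation with respect to $\sigma$, we have $\Theta^*\nu=0$ at $\sigma$-almost every point of $E$. By Lemma 2.1(b), $\sigma$-almost all of $E$ lies in $Z(\mathcal C\nu)$. The function
$$u(z)=\int\log|z-\zeta|\,dm(\zeta)-\log|z-\lambda|$$
is subharmonic on $\mathbb C\setminus\{\lambda\}$, where $\Delta u=2\pi m$. Since $\mathcal C\nu=1+(z-\lambda)\mathcal Cm$, we have $2\partial u=-\mathcal C\nu/(z-\lambda)$. Therefore
$$\Delta u(Z(\nabla u))\ge2\pi m(E)>0.$$
This contradicts Proposition 3.1 and proves Theorem A. ∎

## 5. Points of infinite density

We need a local, complex form of part of Tolsa's theorem in [T2]. The proof uses blow-ups to symmetric measures, as in [M1], and a form of the quadratic identity in [MPV]. The truncation by a Lipschitz function is in the style of Nazarov, Treil and Volberg.

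**Proposition 5.1.** *Let $\mu$ be a finite complex measure. Then $M\mu(x)<\infty$ at $|\mu|$-almost every $x$ for which $\mathcal C_*\mu(x)<\infty$ and $\mu(\{x\})=0$.*

*Proof.* Suppose not. Fix a small absolute constant $\kappa\in(0,1/6)$, to be chosen at the end. Write $\sigma=|\mu|$ and $\mu=b\sigma$. By Lemma 2.3(a), we may assume that $\mu$ has compact support, $\|\mu\|=1$ and $|\mu(\mathbb C)|>3/4$, and that there is a compact set $E$ containing no atoms with
$$\sigma(E^c)<\kappa^2,\qquad \mathcal C_*\mu\le N\ \text{ and }\ M\mu=\infty\ \text{ on }E.$$
For $x\in E$ define
$$r_\Lambda(x)=\max\{r:\sigma(B(x,r))\ge\Lambda r\}\in(0,1/\Lambda].$$

*Step 1: blow-ups are lines.* Fix a $\sigma$-Lebesgue point $x\in E$ of $b$ and $1_E$. With $r=r_\Lambda(x)$, put
$$\mu_\Lambda(T)=\frac{\mu(x+rT)}{\Lambda r},\qquad\sigma_\Lambda=|\mu_\Lambda|,\qquad E_\Lambda=\frac{E-x}{r}.$$
Then $\sigma_\Lambda(B(0,t))\le t$ for $t\ge1$, with equality at $t=1$. Also $\mathcal C_*\mu_\Lambda\le N/\Lambda$ on $E_\Lambda$. As $\Lambda\to\infty$, the measures $\mu_\Lambda-b(x)\sigma_\Lambda|_{E_\Lambda}$ tend to zero in variation on bounded sets.

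Let $\nu$ be a weak limit of $\sigma_\Lambda$ along a sequence $\Lambda\to\infty$. Then $\nu(B(0,t))\le t$ for $t\ge1$, with equality at $t=1$. We claim that $\nu$ is one half of length measure on a line through $0$.

Every point of $X=\operatorname{supp}\nu\cup\{0\}$ is a limit of points of $E_\Lambda$. Passing to the limit in smoothly truncated Cauchy integrals, and taking conjugates, gives
$$\int\vartheta(|\zeta-y|)(\zeta-y)\,d\nu(\zeta)=0\qquad(y\in X,\ \vartheta\in C_c^1(0,\infty)).\tag{5.1}$$
By dominated convergence this also holds for Gaussian $\vartheta$. Thus
$$H_R(y)=\int e^{-|\zeta/R-y|^2}d\nu(\zeta)$$
has zero gradient on $X/R$. Put $h(R)=H_R(0)$. This function is positive, nondecreasing and $O(R)$. The third derivatives of $H_R$ on the unit disc are $O(h(2R))$.

If $X$ contained two linearly independent vectors, Taylor's formula would give $D^2H_R(0)=O(h(2R)/R)$. Since $\Delta H_R(0)=2R^3(h/R^2)'$, integration from $R$ to infinity would give
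$$h(R)\le CR^2\int_R^\infty h(2t)\,t^{-4}dt.$$
This yields first $h=O(1)$ and then $h=O(1/R)$, which is impossible. So $X$ lies on a line. By (5.1), $\nu$ is invariant under reflection in each point of $X$.

Suppose $p$ is an isolated point of $\operatorname{supp}\nu$, with mass $m_0$. Choose $\delta$ so that $B(p,4\delta)$ contains no other point of the support. The compact set $Y=E_\Lambda\cap B(p,\delta)$ has $\sigma_\Lambda(Y)\to m_0$ and contains no atoms. Its diameter $d\in(0,2\delta]$ is attained at two points $y,y'$.

On $Y$, the function $\ell(\zeta)=(\zeta-y)/(y'-y)$ satisfies $|\ell|\le1$ and $\operatorname{Re}\ell\ge0$. After interchanging $y$ and $y'$ if necessary, $\operatorname{Re}\ell\ge1/2$ on at least half the mass of $Y$. On $B(p,3\delta)$, the measure $\mu_\Lambda$ differs from $b(x)\sigma_\Lambda|_Y$ by $o(1)$ in variation. Hence
$$\frac{m_0}4-o(1)\le\left|\int_{1/3<|\ell|\le1}\frac{d\mu_\Lambda}{\ell}\right|\le\frac{2Nd}{\Lambda},$$
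a contradiction.

So the support has no isolated points. Composing reflections shows that $\nu$ is invariant under arbitrarily small translations along the line. This proves the claim. It follows that, for all large $\Lambda$,
$$M_{\kappa r_\Lambda(x)}\mu(x)\le2\Lambda.\tag{5.2}$$

*Step 2: a quadratic lower bound.* Put
$$k(\zeta)=\frac{\bar\zeta}{\max(1,|\zeta|^2)},\qquad q(\zeta,\xi)=\frac{k(\zeta)-k(\xi)}{\xi-\zeta},\qquad q(\zeta,\zeta)=k(\zeta)^2.$$
Then $|q(\zeta,\xi)|\le C(1+|\zeta|)^{-1}(1+|\xi|)^{-1}$. The symmetric kernel $K(\zeta,\xi)=q(\zeta,\xi)-k(\zeta)k(\xi)$ is bounded and is continuous off the diagonal. It vanishes when $|\zeta|,|\xi|\ge1$, and
$$K(\zeta,\xi)=-\frac{1-|\zeta|^2}{\xi(\xi-\zeta)}\qquad(|\zeta|<1\le|\xi|).$$
On $\mathbb R\times\mathbb R$ we have $K\le0$, with $K=-1-\zeta\xi$ off the diagonal in $[-1,1]^2$. A rotation multiplies $K$ by a unimodular constant. So every limit $\nu$ from Step 1 satisfies $|\iint K\,d\nu\,d\nu|\ge1$.

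The diagonal is $\nu\times\nu$-null, and the tails of $\iint|K|\,d\sigma_\Lambda d\sigma_\Lambda$ are uniformly small. Hence $\liminf|\iint K\,d\mu_\Lambda d\mu_\Lambda|\ge1$. Moreover,
$$\left|\int k\,d\mu_\Lambda\right|=\left|\int_0^1\mathcal C_t\mu_\Lambda(0)\,2t\,dt\right|\le\frac N\Lambda.$$
With $r=r_\Lambda(x)$, write $k_x(\zeta)=r^{-1}k(\frac{\zeta-x}r)$ and $q_x(\zeta,\xi)=r^{-2}q(\frac{\zeta-x}r,\frac{\xi-x}r)$. We conclude that, for all large $\Lambda$,
$$\left|\iint q_x\,d\mu\,d\mu\right|\ge\frac{\Lambda^2}2.\tag{5.3}$$

*Step 3: a measure of small norm.* From now on all constants are absolute. Fix $\Lambda\ge N/\kappa$ so large that there is a compact set $F\subset E$ with $\sigma(F^c)<\kappa^2$, on which (5.3) holds and (5.2) holds with $3\Lambda$ in place of $\Lambda$. By Lusin's theorem we may take $r(x)=r_\Lambda(x)$ continuous on $F$. Set
$$V=\bigcup_{x\in F}B(x,r(x)),\qquad\rho(\zeta)=\min_{x\in F}\big(r(x)+|\zeta-x|\big).$$
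The set $V$ is compact. The function $\rho$ is $1$-Lipschitz and bounded below by a positive number.

Comparing discs about $\zeta$ with discs about a minimizing $x$ gives $M_{\rho(\zeta)}\mu(\zeta)\le2\Lambda$ for all $\zeta$. Together with Lemma 2.1(a), this gives
$$|\mathcal C_t\mu(\zeta)|\le C\Lambda/\kappa\qquad(\kappa\rho(\zeta)\le t\le\rho(\zeta)).\tag{5.4}$$
For $\zeta\in F$ we have $r_{3\Lambda}(\zeta)<\rho(\zeta)$, so $M_{\kappa\rho(\zeta)}\mu(\zeta)\le6\Lambda$ by (5.2). Thus
$$w(\zeta)=\sigma(B(\zeta,3\kappa\rho(\zeta)))/\rho(\zeta)$$
is at most $18\kappa\Lambda$ on $F$ and at most $2\Lambda$ everywhere.

Let $\beta(t)=\min(1,(t-1)^+)$, and define
$$\chi(\zeta,\xi)=\beta\left(\frac{|\zeta-\xi|}{\kappa\max(\rho(\zeta),\rho(\xi))}\right),\qquad g(\zeta)=\int\frac{\chi(\zeta,\xi)}{\xi-\zeta}\,d\mu(\xi),\qquad\tau=g\mu.$$
The function $\chi$ differs from $\beta(|\zeta-\xi|/(\kappa\rho(\zeta)))$ by at most $9\kappa$, and only when $\kappa\rho(\zeta)<|\zeta-\xi|<3\kappa\rho(\zeta)$. So $g(\zeta)$ is within $9w(\zeta)$ of an average of the numbers $\mathcal C_t\mu(\zeta)$, $\kappa\rho(\zeta)\le t\le2\kappa\rho(\zeta)$.

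It follows that $|g|\le C\kappa\Lambda$ on $F$. By (5.4), $|g|\le C\Lambda/\kappa$ everywhere. Since $\sigma(F^c)<\kappa^2$,
$$\|\tau\|+\int w\,d\sigma\le C\kappa\Lambda.\tag{5.5}$$

*Step 4: two incompatible capacity estimates.* Let $x\in F$ and $z\in B(x,r(x))$. Symmetry of $\chi$ and Lemma 2.1(a) give
$$\left|\iint\chi q_x\,d\mu\,d\mu\right|=2\left|\int k_x\,d\tau\right|\le C\big(\mathcal C_*\tau(z)+M\tau(z)\big).$$
Where $\chi\ne1$ we have $|\zeta-\xi|\le3\kappa\rho(\zeta)\le(r(x)+|\zeta-x|)/2$, and therefore
$$|q_x(\zeta,\xi)|\le C(r(x)+|\zeta-x|)^{-2}\le C(\rho(\zeta)+|\zeta-z|)^{-2}.$$
Hence
$$\iint(1-\chi)|q_x|\,d\sigma\,d\sigma\le CP(z),\qquad P(z)=\int\frac{\rho(\zeta)w(\zeta)\,d\sigma(\zeta)}{(\rho(\zeta)+|\zeta-z|)^2}.$$
By (5.3), $\mathcal C_*\tau+M\tau+P\ge c\Lambda^2$ on $V$.

If $\eta\ge0$ and $M\eta\le1$, then $\int P\,d\eta\le\int w\,d\sigma$. So (F2) gives $\gamma(\{P>t\})\le Ct^{-1}\int w\,d\sigma$. With (F1), (F3) and (5.5), this yields
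$$\gamma(V)\le C\kappa/\Lambda.$$
On the other hand, Lemma 2.2 applies to $F\subset V$ with constant $2\Lambda$. It gives
$$\tfrac12\le|\mu(F)|\le C\Lambda\gamma(V)+C\kappa^2\le C\kappa.$$
This is false for small $\kappa$. ∎

## 6. Proof of Theorem B

**Part 1.** Let $S$ be the set of non-atoms at which $\mathcal C\mu$ exists and vanishes. On $S$ we have $\mathcal C_*\mu<\infty$. By Proposition 5.1, $M\mu<\infty$ at $|\mu|$-almost every point of $S$. By Lemma 2.1(b) and Theorem A, $\Theta^*\mu>0$ at $|\mu|$-almost every point of $S$.

Discard the exceptional null sets. By the density theorem [M2, Theorem 6.9], $S$ has $\sigma$-finite length and $\mu|_S\ll\mathcal H^1$. Decompose $S$ into a countably rectifiable set and countably many purely unrectifiable Borel sets of finite length. By David's theorem [D], a purely unrectifiable set of finite length has zero analytic capacity. By Lemma 2.3(b), each of these sets is $|\mu|$-null. So $\mu|_S$ is rectifiable.

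**Part 2.** Necessity follows from Part 1. For sufficiency, fix a small $\delta>0$. After a rotation, the given set contains a compact set $E$ of positive length in a Lipschitz graph $\Gamma=\{t+ia(t)\}$ with $\|a'\|_\infty\le\delta$. Let $E_0$ be the projection of $E$ to $\mathbb R$, and put
$$F(z)=\int_E\frac{d\zeta}{\zeta-z},\qquad F_0(z)=\int_{E_0}\frac{dt}{t-z},\qquad f=\sinh(F/2).$$
The function $f$ is holomorphic off $E$, vanishes at infinity, and is not identically zero. By Plemelj's formula for Lipschitz graphs [T3, Theorem 8.8], $F^+-F^-=2\pi i$ almost everywhere on $E$. So $f^+=-f^-$ there.

We check that $f$ is the Cauchy transform of its jump. The functions $e^{\pm F_0}$ map each half-plane into a half-plane. By Kolmogorov's theorem, $e^{\pm F_0(\cdot+iy)/2}$ is bounded in $L^{3/2}_{\rm loc}$, uniformly for $0<|y|<1$.

Next compare $F$ with $F_0$ using
$$\frac1{t-s+i(a(t)-a(s))-iy}=\sum_{n\ge0}\frac{(-i)^n(a(t)-a(s))^n}{(t-s-iy)^{n+1}}.$$
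For $n\ge1$, the $n$-th term differs from a Calderón commutator truncated at $|y|$ by at most $(C\delta)^n$ times a Poisson kernel. By [C], it is a Calderón–Zygmund operator with constants at most $(C\delta)^n$. Hence
$$s\mapsto F(s+ia(s)+iy)-F_0(s+iy)$$
has BMO norm $O(\delta)$ and bounded $L^2$ norm, uniformly in $y$.

For small $\delta$, the John–Nirenberg and Hölder inequalities now show that $f(\cdot+iy)$ is bounded in $L^{6/5}_{\rm loc}(\Gamma)$. It therefore converges to $f^\pm$ in $L^1_{\rm loc}(\Gamma)$ as $y\to0^\pm$. Cauchy's formula gives
$$f=\mathcal C\mu,\qquad\mu=\frac{f^+-f^-}{2\pi i}\,d\zeta|_E\ne0.$$
By Plemelj's formula again, $\mathcal C\mu=(f^++f^-)/2=0$ almost everywhere on $E$. ∎

## 7. Proof of Theorem C

It suffices to treat bounded Wiener regular domains [G, §2.2]. In such a domain, extend the Green function of the adjoint operator by zero. Away from the pole this gives a continuous $u\ge0$ in $W^{1,2}_{\rm loc}$ that vanishes on the boundary, and $\operatorname{div}(A^T\nabla u)$ is the elliptic measure $\omega$. Since $\{\Theta^*\omega>0\}$ has $\sigma$-finite length, Theorem C follows from the next statement.

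**Proposition 7.1.** *Let $A$ be uniformly elliptic and $C^\alpha$ in $U$, where $0<\alpha<1$. Let $u\in C(U)\cap W^{1,2}_{\rm loc}(U)$ be nonnegative, with $\operatorname{div}(A\nabla u)=\omega\ge0$. Then $\Theta^*\omega>0$ at $\omega$-almost every point of $\{u=0\}$.*

*Proof.* The statement is local and invariant under $C^{1,\alpha}$ changes of variable. A $C^\alpha$ metric has $C^{1,\alpha}$ isothermal coordinates, by the Korn–Lichtenstein theorem. So we may assume that the symmetric part of $A$ is $sI$, with $s\in C^\alpha$ positive.

Work in a disc $D\Subset U$ and suppose the conclusion fails. Choose a compact set $E\subset D\cap\{u=0\}$ with $\omega(E)>0$, on which $\Theta^*\omega=0$ and $M(\omega|_D)$ is bounded. All radii below are small. We will modify $u$ so that Theorem A applies.

*Step 1: standard estimates.* Put $S(z,r)=\sup_{B(z,3r)}u$. Caccioppoli's inequality gives
$$\int_{B(z,r)}|\nabla u|+r\,\omega(B(z,r))\le CrS(z,r).\tag{7.1}$$
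For $x\in E$ we also have
$$\sup_{B(x,r)}u\le C\int_0^{8r}\omega(B(x,t))\frac{dt}t.\tag{7.2}$$
To see this, write $u=h-G\omega$ in $B(x,2r)$, where $h\ge u$ solves the homogeneous equation and $G$ is the Green operator of that disc. Harnack's inequality bounds the left side of (7.2) by $Ch(x)=C\,G\omega(x)$. Now use the Green function bound $G(y,\zeta)\le C\log(8r/|y-\zeta|)$ [DK].

Let $E_r$ be the $r$-neighbourhood of $E$. For $z\in E_r$, (7.2) gives $S(z,r)\le Cr$. Splitting the integral at $t=r^2$ also gives
$$S(z,r)\le Cr^2+C\log(1/r)\,\omega(B(z,33r)).$$
Therefore
$$\sup_{E_r}S(\cdot,r)\le Cr,\qquad\int_{E_r}S(\cdot,r)\le Cr^2\log(1/r).\tag{7.3}$$

*Step 2: freezing the coefficients.* Put
$$\mu=s^{-1}\omega|_D,\qquad p=\frac1{2\pi}\log|\cdot|*\mu,\qquad w=u-p.$$
If $\phi$ is smooth and supported in $B(z,r)$, then
$$s(z)\int u\,\Delta\phi=\int\phi\,d\omega+\int(A-A(z))\nabla u\cdot\nabla\phi.$$
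Hölder continuity and (7.1) give
$$\left|\int w\,\Delta\phi\right|\le Cr^{1+\alpha}S(z,r)\|\nabla\phi\|_\infty.\tag{7.4}$$

Set $r_k=2^{-k}$, $w_k=\psi_{r_k}*w$ and $d_k=w_{k+1}-w_k$. Since $\psi_{1/2}-\psi$ is radial with integral zero, it equals $\Delta\Phi$ for a smooth $\Phi$ supported in $B(0,1)$. Thus $d_k=w*\Delta[\Phi(\cdot/r_k)]$. From (7.4),
$$|\nabla^jd_k(z)|\le Cr_k^{\alpha-j}S(z,r_k)\quad(j=0,1,2),\qquad|\Delta w_k(z)|\le Cr_k^{\alpha-2}S(z,r_k).\tag{7.5}$$

*Step 3: the modification.* Take smooth cutoffs $\chi_k$, equal to $1$ near $E$ and supported in $E_{r_k}$, with $|\nabla^j\chi_k|\le Cr_k^{-j}$. By (7.3) and (7.5),
$$\|\chi_kd_k\|_{C^1}\le Cr_k^\alpha,\qquad\|\Delta(\chi_kd_k)\|_{L^1}\le Ckr_k^\alpha.$$
So for large $k_0$, the function
$$\tilde w=w_{k_0}+\sum_{k\ge k_0}\chi_kd_k$$
is $C^1$ in a neighbourhood of $E$ and has integrable Laplacian there. On $E$ the series telescopes. Thus $\nabla\tilde w=\lim\nabla w_k$ everywhere on $E$, and $\Delta\tilde w=\lim\Delta w_k$ area almost everywhere on $E$.

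At area almost every $x\in E$ we have $\omega(B(x,r))=O(r^2)$, so $S(x,r)=O(r^2)$ by (7.2). By (7.5), $\Delta\tilde w=0$ almost everywhere on $E$. Hence
$$\Delta(p+\tilde w)|_E=\mu|_E\ne0.\tag{7.6}$$

Finally, let $x\in E$. By (7.1) and (7.2), $x\in Z(\nabla u)$. Therefore
$$\psi_{r_k}*\nabla p(x)=\psi_{r_k}*\nabla u(x)-\nabla w_k(x)\longrightarrow-\nabla\tilde w(x).$$
Since $\partial p=-\mathcal C\mu/(4\pi)$, Lemma 2.1(b) shows that the mean oscillation of $\nabla p$ on $B(x,r)$ tends to zero. As $\nabla\tilde w$ is continuous, it follows that $x\in Z(\partial(p+\tilde w))$.

Theorem A, applied to $f=\partial(p+\tilde w)$, now contradicts (7.6). ∎
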